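\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}

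\title[A $p$-adic Schneider theorem]{A $p$-adic Schneider theorem for Shimura curves and Rapoport--Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $p$-adic counterpart of the theorems of Schneider and of Cohen, Shiga and Wolfart. If a point of Drinfeld's upper half plane and its image on a Shimura curve are both algebraic, then the image is a CM point. The same holds for the Rapoport--Zink uniformization of any basic isogeny class. The main ingredient is a Schwarz lemma on the $p$-adic completion of the universal vector extension of an abelian scheme, in which the Hodge--Tate periods take the place of the period lattice.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Special values of $p$-adic uniformization}
Let $p$ be any prime, and fix an embedding $\Qbar\subset\Cp$. Let $B$ be an indefinite quaternion algebra over $\Q$ ramified at $p$. Let $S$ be a connected Shimura curve over $\Qbar$ attached to $B$, with level maximal at $p$. Denote by $B'$ the definite quaternion algebra obtained from $B$ by exchanging the invariants at $p$ and $\infty$. Choose an isomorphism $B'\otimes\Q_p\simeq M_2(\Q_p)$ under which the elements of $B'$ have algebraic entries. The theorem of \v{C}erednik and Drinfeld \cite{Dr,BC} provides a uniformization
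\[
\pi:\Omega=\mathbf P^1(\Cp)-\mathbf P^1(\Q_p)\longrightarrow S(\Cp),
\]
which identifies $S(\Cp)$ with the quotient of $\Omega$ by a $p$-arithmetic subgroup of $B'^\times/\Q^\times$. Two choices of the isomorphism differ by an element of $\mathrm{PGL}_2(\Qbar\cap\Q_p)$, so the notion of an algebraic point of $\Omega$ is intrinsic.

Schneider \cite{Sch} proved that a point $\tau$ of the complex upper half plane and its invariant $j(\tau)$ are both algebraic only when $\tau$ is imaginary quadratic. Cohen \cite{Coh} and Shiga--Wolfart \cite{SW} extended this to abelian varieties, using W\"ustholz's analytic subgroup theorem \cite{Wu}. The $p$-adic counterpart is the following.

\begin{conj}
If $\tau\in\Omega$ and $\pi(\tau)$ are both algebraic, then $\pi(\tau)$ is a CM point.
\end{conj}

The number $\tau$ is a quotient of $p$-adic periods of the kind introduced by Andr\'e \cite{An1,An2}. The conjecture is an instance of the expectation that such periods satisfy only relations of geometric origin; see Ancona--Fr\u{a}\c{t}il\u{a} \cite{AF} for a general framework.

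Several neighbouring results are known. For Tate's uniformization there are the theorems of Bertrand \cite{Be} and of Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}. Yu \cite{Yu} proved Schneider's theorem for Drinfeld modules in positive characteristic, and Chambert-Loir and Loeser \cite{CL} proved an Ax--Lindemann theorem for $\pi$. Howe \cite{Ho} and Howe--Klevdal \cite{HK} obtained local analogues, which concern transcendence over $p$-adic fields and complex multiplication of $p$-divisible groups. The usual $p$-adic analytic subgroup theorem \cite{FP} does not reach the conjecture: it is a statement about logarithms of points, and the $p$-adic exponential has no periods. A proof of the $p$-adic Schanuel conjecture was announced by OpenAI in December 2026 (see the account in \cite{VP}). That conjecture concerns the ordinary exponential function and is not used here.

\subsection{Statement of the main results}
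Our first result settles the conjecture.

\begin{thmA}\label{T:A}
Let $\tau\in\Omega$ be such that $\pi(\tau)\in S(\Qbar)$. Then $\tau$ is algebraic if and only if $\pi(\tau)$ is a CM point.
\end{thmA}

We deduce it from a theorem in all dimensions. Let $A$ be an abelian variety over $\Qbar$ with good reduction $A_0$ over $\overline{\mathbf F}_p$. Put
\[
H=H^1_{\rm dR}(A)\otimes_{\Qbar}\Cp,\qquad \cE=\End(A_0)\otimes\Qbar,
\]
and let $F^1\subset H$ be the Hodge filtration. Every $\xi\in\cE$ induces an endomorphism $\xi^*$ of $H$ by crystalline functoriality. We call a subspace of $H$ \emph{algebraic} if it is of the form $\xi^*H$ with $\xi\in\cE$.

\begin{thmA}\label{T:B}
The smallest algebraic subspace containing $F^1$ is the sum of those eigenspaces of the centre of $\End(A)\otimes\Q$ on $H$ which meet $F^1$ non-trivially. In particular, $F^1$ is algebraic if and only if $A$ has complex multiplication.
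\end{thmA}

Suppose for example that $A_0$ is supersingular of dimension $g$. Then $\cE\simeq M_{2g}(\Qbar)$, and $H$ has a basis in which $\cE$ acts by algebraic matrices. After reordering this basis, $F^1$ is the row space of a matrix $(1_g\ \ \tau)$ with $\tau\in M_g(\Cp)$. Theorem~\ref{T:B} says that $\tau$ is algebraic exactly when $A$ has complex multiplication. If $\End(A)=\Z$, it says that the $2g$ columns of $(1_g\ \ \tau)$ are linearly independent over $\Qbar$. For $g=1$, the number $\tau$ is the Gross--Hopkins period of $A$.

In general, let $I$ be a connected reductive $\Q$-subgroup of the unit group of $\End(A_0)\otimes\Q$, and consider the condition
\begin{equation}\label{bas}\tag{bas}
\begin{gathered}
\text{some cocharacter of $I_{\Cp}$ acts with weight $1$ on $F^1$}\\
\text{and with weight $0$ on a complement of $F^1$.}
\end{gathered}
\end{equation}
Under \eqref{bas}, the stabilizer $P_A\subset I_{\Cp}$ of $F^1$ is a parabolic subgroup. It is thus a $\Cp$-point of a flag variety of $I$, and this variety is defined over $\Qbar$.

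\begin{thmA}\label{T:C}
Assume \eqref{bas}. Then $P_A$ is defined over $\Qbar$ if and only if $A$ has complex multiplication.
\end{thmA}

This covers the uniformization of a basic isogeny class in a Shimura variety of PEL type \cite[Theorem 6.30]{RZ}, including the uniformizations by Drinfeld's spaces of higher dimension. There one takes for $I$ the identity component of the group of self-quasi-isogenies respecting the additional structures. Condition \eqref{bas} holds because the class is basic, and $P_A$ is the value of the period morphism.

\subsection{The method}
The deduction of these theorems from a statement about differential forms follows the pattern of the complex case \cite{Coh,SW}. The statement we need is the following.

\begin{prop}\label{P:form}
Let $A$ and $X$ be abelian varieties over $\Qbar$ with good reductions $A_0$ and $X_0$, and let $\xi:A_0\to X_0$ be a non-zero homomorphism. Let $\omega$ be an invariant differential on $X$, defined over $\Qbar$, whose restriction to every non-zero abelian subvariety is non-zero. Then $\xi^*\omega\neq0$ in $H^1_{\rm dR}(A)\otimes\Cp$.
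\end{prop}

Suppose that $\xi^*\omega=0$. A multiple of $\xi$ lifts to a $p$-adic analytic homomorphism from the completion $E$ of the universal vector extension of $A$ to $X$, and this homomorphism is tangent to the hyperplane $\ker\omega$. We apply Baker's method in the form used for complex periods \cite{Wu,BW}. That is, we construct a section vanishing to high order at the origin along $\ker\omega$, extrapolate to torsion points, and conclude by Philippon's zero estimate \cite{Ph}. For other uses of universal vector extensions in transcendence proofs, see \cite{Bo}.

Over $\C$, the extrapolation works because a zero at the origin is repeated at every period. Our substitute is the Schwarz lemma of Theorem~\ref{T:Schwarz}, which rests on two observations. First, in characteristic $p$ the universal vector extension contains an abelian subvariety, and a zero of high order spreads along it. Second, the points of $E$ reducing to this subvariety include the Hodge--Tate periods, which span the vector part of $E$. We therefore get approximate zeros on a whole lattice, and Amice's interpolation \cite{Am} converts them into a strong upper bound.

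In \S\ref{S:UVE} we collect the facts about universal vector extensions that we use. We prove the Schwarz lemma in \S\ref{S:Schwarz}, Proposition~\ref{P:form} in \S\ref{S:Baker}, and the main theorems in \S\ref{S:main}.

\subsection*{Notation and conventions}
We write $\cO$ for the ring of integers of $\Cp$ and $k=\overline{\mathbf F}_p$ for its residue field, and we normalize $|p|=p^{-1}$. The Gauss norm of $\phi\in\Cp\langle y_1,\dots,y_g\rangle$ is denoted by $\|\phi\|$. It equals the supremum of $|\phi|$ on $\cO^g$. Vectors carry the maximum norm. For a multi-index $\beta$ we put $|\beta|=\sum\beta_i$.

A vector bundle is said to be \emph{filtered by} a line bundle $\cN$ if it has a finite filtration by subbundles whose graded pieces are all isomorphic to $\cN$.

\section{Review of universal vector extensions}\label{S:UVE}

\subsection{Crystalline functoriality}\label{SS:crys}
Let $K\subset\Cp$ be a finite extension of $\Q_p$, with ring of integers $\fo$ and uniformizer $\varpi$. Let $\cA$ be an abelian scheme over $\fo$ of relative dimension $g\geq1$, with universal vector extension
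\[
0\longrightarrow V\longrightarrow\cA^\natural\longrightarrow\cA\longrightarrow0,\qquad V\simeq\mathbf G_a^g.
\]
The invariant differentials on $\cA^\natural$ form the module $H^1_{\rm dR}(\cA/\fo)$, and those pulled back from $\cA$ form the Hodge filtration \cite[Chapter I]{MM}. We denote by $E=E(\cA)$ the $p$-adic formal completion of $\cA^\natural$. It is smooth over $\fo$, with geometrically integral special fibre.

The universal vector extension is a crystal \cite[Chapter II, \S1]{MM}, and the ideal $p^2\fo$ has topologically nilpotent divided powers. Hence a homomorphism $\xi:\cA\otimes\fo/p^2\to\cX\otimes\fo/p^2$, where $\cX$ is another abelian scheme over $\fo$, induces a homomorphism of formal group schemes
\[
\xi^\natural:E(\cA)\longrightarrow E(\cX)
\]
lifting the map given by $\xi$ modulo $p^2$. This construction respects sums and composition, and it gives the usual map when $\xi$ is defined over $\fo$. The crystalline map $\xi^*$ is the pull-back of invariant differentials by $\xi^\natural$. Every homomorphism between the special fibres has a non-zero multiple which lifts, uniquely, to $\fo/p^2$ \cite[Lemma 1.1.3]{Ka}. So $\xi^*$ is defined after inverting $p$ for all homomorphisms between the special fibres.

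\subsection{The Hodge--Tate periods}
Let $\widetilde A$ be the group of sequences $a=(a_n)_{n\geq0}$ in $\cA(\cO)$ with $pa_{n+1}=a_n$. Choose lifts $\tilde a_n\in E(\cO)$. The point $p^n\tilde a_n$ lies over $a_0$ and is independent of the lift modulo $p^nV(\cO)$. Since $p\tilde a_{n+1}$ is also a lift of $a_n$, the limit
\[
\theta(a)=\lim_{n\to\infty}p^n\tilde a_n
\]
exists and defines a homomorphism $\theta:\widetilde A\to E(\cO)$. Its restriction to the Tate module takes values in $V(\cO)$ and is, up to sign, the Hodge--Tate map; see \cite{Col} and \cite[Chapter I, \S2]{MM}. By Tate's theorem \cite[\S4]{Ta}, the image of this restriction spans $V(\Cp)$ over $\Cp$.

Put $\cZ=\theta(\widetilde A)$, and let $Z\subset\cA^\natural_k$ be the image of multiplication by $p$, with its reduced structure. Since $p$ kills $V_k$, the group $Z$ is a quotient of $\cA_k$, and so it is an abelian variety. It maps onto $\cA_k$, so its dimension is $g$.

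\begin{lm}\label{L:Z}
The group $\cZ$ has the following properties.
\begin{enumerate}
\item[(i)] $p\cZ=\cZ$ and $E(\cO)=\cZ+V(\cO)$.
\item[(ii)] Every point of $\cZ$ reduces to a point of $Z(k)$.
\item[(iii)] $\cZ$ contains every torsion point of $E(\cO)$ of order prime to $p$.
\item[(iv)] $\cZ\cap V(\cO)$ contains a basis $\lambda_1,\dots,\lambda_g$ of $V(\Cp)$.
\end{enumerate}
\end{lm}

\begin{proof}
The group $\widetilde A$ is $p$-divisible, and it maps onto the divisible group $\cA(\cO)=\cA(\Cp)$. This gives (i), and (ii) follows from $\cZ=p\cZ$. A point $x$ of order prime to $p$ has a compatible system of $p$-power division points in the group it generates. Taking these as the $\tilde a_n$ gives (iii). Part (iv) is Tate's theorem.
\end{proof}

\section{A Schwarz lemma on the universal vector extension}\label{S:Schwarz}

Let $J$ be a section of a vector bundle $\cV$ on the formal scheme $E$. For $x\in E(\cO)$, we write $|J(x)|\leq1$ for the norm of $J(x)$ in the free $\cO$-module $x^*\cV$.

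\begin{thm}\label{T:Schwarz}
Let $\cM$ be a line bundle on $E$. There are constants $c,C>0$, depending only on $\cA$ and $\cM$, with the following property. Let $D\geq1$ and $T\geq CD$ be integers, let $\cV$ be a vector bundle on $E$ filtered by $\cM^{\otimes D}$, and let $J$ be a section of $\cV$ vanishing to order at least $T$ at the origin. Then
\[
|J(z)|\leq\exp\bigl(-c\,T\sqrt{T/D}\,\bigr)\qquad\text{for all }z\in\cZ.
\]
\end{thm}

The constants do not depend on the rank of $\cV$. Note also that the infinitesimal neighbourhoods of the zero section are flat over $\fo$, so the order of vanishing may be computed after inverting $p$.

\subsection{Propagation of zeros in characteristic $p$}

\begin{lm}\label{L:spread}
Let $G$ be a smooth connected commutative algebraic group over $k$, let $Z\subset G$ be an abelian subvariety, and let $\cN$ be a line bundle on $G$. Suppose that every non-zero section of $\cN|_Z$ vanishes at the origin to order at most $\nu$. If a section $s$ of a bundle $\mathcal W$ filtered by $\cN$ vanishes at the origin to order at least $T$, then it vanishes to order at least $T-\nu$ at every point of $Z$.
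\end{lm}

\begin{proof}
We may assume that $s\neq0$. Let $j$ be its exact order of vanishing along $Z$. The leading term of $s$ along $Z$ is a non-zero section $s'$ of
\[
\mathcal W|_Z\otimes\Sym^j(N_{Z/G}^\vee).
\]
In local coordinates adapted to $Z$, one sees that $s'$ vanishes at the origin to order at least $T-j$. The normal bundle $N_{Z/G}$ is trivialized by translations, so the displayed bundle is filtered by $\cN|_Z$. Take the smallest step of the filtration containing $s'$, and project to the corresponding graded piece. We obtain a non-zero section of $\cN|_Z$ vanishing to order at least $T-j$ at the origin. Hence $T-j\leq\nu$.
\end{proof}

\subsection{Interpolation on a lattice}
The next lemma is a form of Amice's theorem on bases of locally analytic functions \cite{Am}.

\begin{lm}\label{L:Amice}
Let $r,h\geq1$ and $\phi\in\cO\langle y_1,\dots,y_g\rangle$. For $a\in\{0,\dots,p^r-1\}^g$, write $\phi(a+p^ry)=\sum_\beta c_{a,\beta}y^\beta$. Then
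\[
\max_{a,\beta}|c_{a,\beta}|\leq\max\Bigl(\,|(p^r)!|^h,\ \max_{a}\max_{\beta_1,\dots,\beta_g<h}|c_{a,\beta}|\Bigr).
\]
\end{lm}

\begin{proof}
In one variable, put
\[
Q(y)=\prod_{b=0}^{p^r-1}(y-b),\qquad q=\frac{Q}{(p^r)!},\qquad e_a(y)=\prod_{b\neq a}\frac{y-b}{a-b}\quad(0\leq a<p^r).
\]
For every $a$ we have $\prod_{b\neq a}|a-b|=|(p^r-1)!|$, and each factor satisfies $|a-b|>|p^r|$. It follows that $q(b+p^ry)$ and $e_a(b+p^ry)$ have integral coefficients. Modulo $p$, the first is a non-zero multiple of $y$. The second is $1$ if $a=b$ and $0$ otherwise.

Consider the products $\prod_ie_{a_i}(y_i)q(y_i)^{\beta_i}$ with all $\beta_i<h$. On the polydisc $a+p^r\cO^g$ such a product reduces to a non-zero multiple of $y^\beta$, and on the other polydiscs it reduces to zero. These $(hp^r)^g$ products are therefore linearly independent, and they form a basis of the polynomials of degree less than $hp^r$ in each variable. Expanding such a polynomial in this basis shows that, for it, $\max|c_{a,\beta}|$ is attained at an index with all $\beta_i<h$.

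For general $\phi$, division by the monic polynomials $Q(y_i)^h$ gives
\[
\phi=\phi_0+\sum_{i=1}^gQ(y_i)^h\phi_i,
\]
where $\phi_0$ has degree less than $hp^r$ in each variable and $\|\phi_i\|\leq1$. The sum contributes at most $|(p^r)!|^h$ to each $|c_{a,\beta}|$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Schwarz}}
We abbreviate $V(\cO)$ to $V$. For a lattice $M\subset V$, put
\[
N(M)=\sup\{\,|J(z+v)| : z\in\cZ,\ v\in M\,\}.
\]
For $z\in E(\cO)$, the pull-back of $\cV$ by $v\mapsto z+v$ is a successive extension of invertible $\cO\langle v_1,\dots,v_g\rangle$-modules. These are free, because a generator over $k[v_1,\dots,v_g]$ lifts by Nakayama's lemma. So the pull-back is free, and we may regard $J(z+v)$ as a vector of power series in $\cO\langle v\rangle$.

Let $M=\bigoplus_i\cO\lambda_i$, with $\lambda_i$ as in Lemma~\ref{L:Z}, and fix $e\geq1$ with $p^eV\subset M\subset V$. Fix a very ample divisor $\Theta$ on $Z$, and put $c_0=\max(1,(\cM|_Z\cdot\Theta^{g-1}))$. Let $n$ be the largest integer with
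\begin{equation}\label{E:n}
c_0Dp^{2n}\leq T/2.
\end{equation}
We take $C$ so large that $n>2e$ and $T\geq8g$.

\medskip
\emph{Step 1.} We show that
\begin{equation}\label{E:drop}
N(p^nV)\leq p^{-eT/2}N(p^{n-e}V).
\end{equation}
By Lemma~\ref{L:Z}(i), $N(p^nV)$ is the supremum of $|[p^n]^*J|$ on $E(\cO)$. We may assume that it is non-zero. Write $[p^n]^*J=\varpi^bJ_n$, where the reduction $\overline J_n$ of $J_n$ to $\cA^\natural_k$ is non-zero. Then $N(p^nV)=|\varpi|^b$, and this value is attained at a point $x+v_0$ with $x\in\cZ$ and $v_0\in V$.

The section $\overline J_n$ vanishes to order at least $T$ at the origin, and it belongs to a bundle filtered by $\cN=[p^n]^*\cM^{\otimes D}$. On $Z$, the bundle $\cN$ is numerically equivalent to $\cM^{\otimes Dp^{2n}}$. The multiplicity of an effective divisor at a point is at most its degree with respect to $\Theta$. By \eqref{E:n}, Lemma~\ref{L:spread} therefore applies with $\nu=T/2$. By Lemma~\ref{L:Z}(ii), $\overline J_n$ vanishes to order at least $T/2$ at the reduction of $x$.

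Write $J(p^nx+v)=\sum_\beta c_\beta v^\beta$. By the choice of $x$,
\[
\max_\beta|c_\beta|\,p^{-n|\beta|}=N(p^nV).
\]
The reduction of $\varpi^{-b}J(p^nx+p^nv)$ is the restriction of $\overline J_n$ to the coset of $V_k$ through the reduction of $x$. It has no terms of degree less than $T/2$. So the maximum is attained at an index with $|\beta|\geq T/2$. For this index,
\[
N(p^{n-e}V)\geq|c_\beta|\,p^{-(n-e)|\beta|}\geq p^{eT/2}N(p^nV),
\]
which is \eqref{E:drop}.

\medskip
\emph{Step 2.} Put $r=n-2e$, $h=\lfloor T/(8g)\rfloor$ and $m=N(p^rM)$. Since $p^nM\subset p^nV$ and $p^{n-e}V\subset p^rM$, inequality \eqref{E:drop} gives
\[
N(p^nM)\leq p^{-eT/2}m.
\]
Fix $z\in\cZ$ and put $\phi(y)=J(z+\sum_iy_i\lambda_i)$. For every $a\in\Z^g$, the point $z+\sum_ia_i\lambda_i$ again belongs to $\cZ$. Hence
\[
\|\phi(a+p^ny)\|\leq p^{-eT/2}m.
\]
If all $\beta_i<h$, then $|\beta|\leq T/8$. The coefficient of $y^\beta$ in $\phi(a+p^ry)$ then has norm at most
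\[
p^{2e|\beta|-eT/2}m\leq p^{-eT/4}m.
\]
Applying Lemma~\ref{L:Amice} to each component of $\phi$, we get
\[
\|\phi(p^ry)\|\leq\max\bigl(|(p^r)!|^h,\ p^{-eT/4}m\bigr).
\]
The supremum of the left-hand side over $z\in\cZ$ is $m$. Since $p^{-eT/4}<1$, it follows that
\[
m\leq|(p^r)!|^h\leq p^{-hp^{r-1}}.
\]
Finally, $h\geq T/(16g)$, and the maximality of $n$ gives $p^{n+1}>\sqrt{T/(2c_0D)}$. Since $|J(z)|\leq m$ for all $z\in\cZ$, the theorem follows. \qed

\section{The transcendence argument}\label{S:Baker}

\subsection{The zero estimate}
We use the following special case of \cite[Th\'eor\`eme 2.1]{Ph}.

\begin{thm}[Philippon]\label{T:zero}
Let $X\subset\mathbf P^N$ be an abelian variety of dimension $d$ over $\Qbar$. There is a constant $c_1$, depending only on $X$ and the embedding, with the following property. Let $W\subset\Lie X$ be a subspace, and let $\Sigma\subset X(\Qbar)$ be a finite subgroup. Suppose that a form of degree $D\geq1$, not identically zero on $X$, vanishes to order at least $T\geq1$ along $W$ at each point of $\Sigma$. Then there is an abelian subvariety $X'\neq X$ such that
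\[
T^{\dim W/(W\cap\Lie X')}\cdot\#\bigl((\Sigma+X')/X'\bigr)\leq c_1D^{\,d-\dim X'}.
\]
\end{thm}

\subsection{Proof of Proposition~\ref{P:form}}
Let $d=\dim X$. If $d=1$, then $\xi$ has a section up to isogeny, so $\xi^*$ is injective. We assume from now on that $d\geq2$ and $\xi^*\omega=0$, and we derive a contradiction. Let $W\subset\Lie X$ be the hyperplane $\ker\omega$.

\medskip
\emph{Step 1: the fixed data.}
Choose $K$ so that $A$ and $X$ extend to abelian schemes $\cA$ and $\cX$ over $\fo$, and so that $\xi$ is defined over the residue field. After replacing $\xi$ by a multiple, \S\ref{SS:crys} gives a homomorphism
\[
f:E=E(\cA)\xrightarrow{\ \xi^\natural\ }E(\cX)\longrightarrow\widehat\cX
\]
to the $p$-adic completion of $\cX$. It satisfies $f^*\omega=0$, and on the special fibre it is the projection to $A_0$ followed by $\xi$.

Embed $X$ in $\mathbf P^N$, and let $L$ be the hyperplane bundle. Choose $\kappa>0$ such that the Hilbert function of $X$ is at least $2(2\kappa)^{d-1}D^d$ for all large $D$. Fix a prime $\ell\neq p$ such that $\xi$ does not kill $A_0[\ell]$ and
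\begin{equation}\label{E:ell}
\ell>c_1(2/\kappa)^{d-1}.
\end{equation}
Reduction identifies $E(\cO)[\ell]$ with $A_0[\ell]$. Thus
\[
\Sigma=f\bigl(E(\cO)[\ell]\bigr)
\]
is a finite subgroup of $X(\Qbar)$ of order at least $\ell$. By Lemma~\ref{L:Z}(iii), we have $\Sigma\subset f(\cZ)$.

Choose homogeneous coordinates $x_0,\dots,x_N$ such that $x_0$ vanishes at no point of $\Sigma$, and put $y_i=x_i/x_0$. Let $F$ be a number field over which $X$, the coordinates, $W$ and the points of $\Sigma$ are defined, and enlarge $K$ to contain $F$. Extend $L$ to a line bundle $\cL$ on the regular scheme $\cX$. After scaling by a common power of $p$, the $x_i$ are sections of $\cL$.

Choose a basis $\partial_1,\dots,\partial_{d-1}$ of $W$ over $F$, viewed as commuting invariant derivations. They preserve the ring of regular functions on the affine open set $\{x_0\neq0\}$. After multiplying them by a positive integer, we may assume that they preserve its subring $\cO_F[y_1,\dots,y_N]$ and that they lie in $p\Lie\cX$.

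All these data are now fixed, and implied constants may depend on them. Let $D$ be a large integer and put
\[
T=\lfloor\kappa D^{d/(d-1)}\rfloor,\qquad\text{so that}\qquad T/D\asymp T^{1/d}.
\]

\medskip
\emph{Step 2: the auxiliary section.}
Express each $\partial_jy_i$ as a polynomial in $y$ over $\cO_F$. Applying $\partial_j$ to a polynomial of degree at most $m$ raises the degree by $O(1)$. At each archimedean place, it multiplies the sum of the absolute values of the coefficients by $O(m)$. Consequently, if $y^\alpha$ is a monomial of degree at most $D$, if $|\beta|<2T$ and if $x\in\Sigma$, then all conjugates of $(\partial^\beta y^\alpha)(x)$ are bounded by $\exp(O(T\log T))$. These numbers have a common denominator of size $\exp(O(T))$.

Select at least $2(2\kappa)^{d-1}D^d$ monomials of degree $D$ in $x_0,\dots,x_N$ which are linearly independent on $X$. We look for a linear combination $P$ of them such that $R=P(1,y_1,\dots,y_N)$ satisfies
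\begin{equation}\label{E:vanish}
(\partial^\beta R)(0)=0\qquad\text{for }|\beta|<2T.
\end{equation}
There are at most $(2T)^{d-1}$ equations, which is at most half the number of unknowns. By Siegel's lemma, there is a non-zero solution whose coefficients lie in $\cO_F$ and have all conjugates bounded by $\exp(O(T\log T))$. The product formula then shows that, for $x\in\Sigma$ and $|\beta|<T$,
\begin{equation}\label{E:Liouville}
(\partial^\beta R)(x)=0\qquad\text{or}\qquad|(\partial^\beta R)(x)|\geq\exp(-O(T\log T)),
\end{equation}
where $|\cdot|$ is the $p$-adic absolute value.

\medskip
\emph{Step 3: extrapolation.}
Let $s=P(x_0,\dots,x_N)$, a section of $\cL^{\otimes D}$ over $\cX$, and put
\[
\Delta=\Spec\fo[w_1,\dots,w_{d-1}]/(w_1,\dots,w_{d-1})^T.
\]
Since $\partial_j\in p\Lie\cX$, the operators $\partial^\beta/\beta!$ preserve the structure sheaf of $\cX$. So Taylor's formula
\[
\mu^*u=\sum_{|\beta|<T}\frac{\partial^\beta u}{\beta!}\,w^\beta
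\]
defines a morphism $\mu:\cX\times\Delta\to\cX$. Let $\mathcal P$ be the direct image of $\mu^*\cL^{\otimes D}$ under the projection to $\cX$. Ordering the monomials $w^\beta$ compatibly with their degree shows that $\mathcal P$ is filtered by $\cL^{\otimes D}$.

We regard $\mu^*s$ as a section $j(s)$ of $\mathcal P$. If $s=us_0$ for a local generator $s_0$ of $\cL^{\otimes D}$, then the coordinates of $j(s)$ in the basis $w^\beta\mu^*s_0$ are the functions $\partial^\beta u/\beta!$ with $|\beta|<T$. By \eqref{E:vanish} and the Leibniz rule, these functions vanish at the origin to order at least $T$ along $W$.

Since $f^*\omega=0$, the homomorphism $f$ carries invariant vector fields on $E$ to $K$-linear combinations of the $\partial_j$. Therefore $J=f^*j(s)$ vanishes at the origin of $E$ to order at least $T$ in all directions. We apply Theorem~\ref{T:Schwarz} with $\cM=f^*\cL$ and $\cV=f^*\mathcal P$. As $\Sigma\subset f(\cZ)$, we obtain
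\begin{equation}\label{E:small}
|j(s)(x)|\leq\exp\bigl(-c\,T\sqrt{T/D}\,\bigr)\qquad\text{for all }x\in\Sigma.
\end{equation}

Suppose that $(\partial^\beta R)(x)\neq0$ for some $x\in\Sigma$ and some $|\beta|<T$, and take $|\beta|$ minimal for this $x$. Choose a local generator $s_1$ of $\cL$ near the reduction of $x$, and write $x_0=u_0s_1$ and $s=us_1^D$. Then $u=u_0^DR$, and by minimality
\[
(\partial^\beta u)(x)=u_0(x)^D(\partial^\beta R)(x).
\]
Here $u_0(x)\neq0$ does not depend on $D$. So \eqref{E:small} gives
\[
|(\partial^\beta R)(x)|\leq\exp\bigl(O(D)-c\,T\sqrt{T/D}\,\bigr).
\]
Since $T\sqrt{T/D}\asymp T^{1+1/(2d)}$, this contradicts \eqref{E:Liouville} for large $D$. Hence $P$ vanishes to order at least $T$ along $W$ at every point of $\Sigma$.

\medskip
\emph{Step 4: conclusion.}
Let $X'$ be the abelian subvariety given by Theorem~\ref{T:zero}. If $X'\neq0$, then $\Lie X'\not\subset W$ by the hypothesis on $\omega$. Thus $\dim W/(W\cap\Lie X')=d-\dim X'\geq1$, and the theorem bounds $T/D$. This is impossible for large $D$.

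If $X'=0$, the theorem gives $T^{d-1}\ell\leq c_1D^d$. For large $D$ we have $T\geq\frac\kappa2D^{d/(d-1)}$, so this contradicts \eqref{E:ell}. Proposition~\ref{P:form} is proved. \qed

\section{Proofs of the main theorems}\label{S:main}

\subsection{Linear relations}
Let $A$, $H$, $F^1$ and $\cE$ be as in the introduction. Put
\[
\cD=\End(A)\otimes\Qbar\subset\cE,\qquad U=H^0(A,\Omega^1_{A/\Qbar}),
\]
so that $F^1=U\otimes_{\Qbar}\Cp$. The algebras $\cD$ and $\cE$ are semisimple. Pull-back makes $U$ a right $\cD$-module and $H$ a right $\cE$-module.

\begin{lm}\label{L:inj}
The map $U\otimes_{\cD}\cE\to H$, $\omega\otimes\xi\mapsto\xi^*\omega$, is injective.
\end{lm}

\begin{proof}
Moving scalars to the first factor, we can write an element of the kernel as $\sum_{i=1}^m\omega_i\otimes\xi_i$, with $\omega_i\in U$ and $\xi_i\in\End(A_0)$. Put
\[
\omega=\sum_i\mathrm{pr}_i^*\omega_i\ \text{ on }A^m,\qquad \xi=(\xi_1,\dots,\xi_m):A_0\to A_0^m,
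\]
so that $\xi^*\omega=0$. Let $Y\subset A^m$ be the largest abelian subvariety on which $\omega$ vanishes. The quotient $X=A^m/Y$ has good reduction, and $\omega$ descends to a differential on $X$ which vanishes on no non-zero abelian subvariety. By Proposition~\ref{P:form}, the composite of $\xi$ with $A_0^m\to X_0$ is zero.

By Poincar\'e's reducibility theorem, there is an idempotent $a=(a_{ij})$ in $M_m(\End(A)\otimes\Q)$ with image $Y$. Then $a^*\omega=0$. Moreover $1-a$ factors through $X$, so $a\xi=\xi$. In other words,
\[
\sum_ia_{ij}^*\omega_i=0\quad\text{for all }j,\qquad\xi_i=\sum_ja_{ij}\xi_j\quad\text{for all }i.
\]
Hence $\sum_i\omega_i\otimes\xi_i=\sum_j\bigl(\sum_ia_{ij}^*\omega_i\bigr)\otimes\xi_j=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:B}}
Let $\epsilon\in\cD$ be the sum of the primitive central idempotents which act non-trivially on $U$. The subspace $\epsilon^*H$ is the sum of eigenspaces described in the theorem. It is algebraic and contains $F^1$.

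Let $H'$ be any algebraic subspace containing $F^1$. Every left ideal of $\cE$ is generated by an idempotent, so $H'$ is the image of an idempotent. Hence $H'=\ker\xi^*$, where $\xi\in\cE$ is the complementary idempotent. By Lemma~\ref{L:inj}, we have $\omega\otimes\xi=0$ in $U\otimes_\cD\cE$ for every $\omega\in U$.

Each simple constituent of the right $\cD$-module $\epsilon\cD$ occurs in $U$, so $\epsilon\cD$ is a quotient of a power of $U$. It follows that $\epsilon\otimes\xi=0$ in $\epsilon\cD\otimes_\cD\cE=\epsilon\cE$. Thus $\epsilon\xi=0$, and $\epsilon^*H\subset\ker\xi^*=H'$. This proves the first assertion.

It remains to see that $F^1=\epsilon^*H$ if and only if $A$ has complex multiplication. The equality says that the Hodge filtration of $H^1_{\rm dR}(A)$ is a sum of eigenspaces of the centre $\mathfrak z$ of $\End(A)\otimes\Q$.

Suppose that it holds, and embed $\Qbar$ in $\C$. Then $H^{1,0}$ and its complex conjugate are sums of eigenspaces of $\mathfrak z$. So every $\mathfrak z$-linear endomorphism of $H^1(A(\C),\Q)$ respects the Hodge structure and comes from $\End(A)\otimes\Q$. This algebra therefore contains a commutative semisimple subalgebra of dimension $2\dim A$.

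Conversely, suppose that $A$ has complex multiplication. It is isogenous to $\prod_iA_i^{n_i}$, where the $A_i$ are simple and pairwise non-isogenous, and $K_i=\End(A_i)\otimes\Q$ is a field of degree $2\dim A_i$. Then $\mathfrak z=\prod_iK_i$, and $F^1$ is the sum of the eigenspaces given by the CM types of the $A_i$. \qed

\subsection{Proof of Theorem~\ref{T:C}}
Suppose that $P_A$ is defined over $\Qbar$, and choose a maximal torus of $P_A$ defined over $\Qbar$. The cocharacter in \eqref{bas} takes values in $P_A$. After conjugation by an element of $P_A(\Cp)$, it takes values in the chosen torus, and its weight one space is still $F^1$. It is now defined over $\Qbar$. Its derivative is an element $\xi$ of $\Lie I_{\Qbar}\subset\cE$ such that $\xi^*$ is a projector onto $F^1$. By Theorem~\ref{T:B}, $A$ has complex multiplication.

Conversely, if $A$ has complex multiplication, then $F^1=\epsilon^*H$. An element $\gamma\in I(\Cp)$ stabilizes $F^1$ if and only if $\epsilon\gamma(1-\epsilon)$ annihilates $H$. The annihilator of $H$ is a two-sided ideal of the semisimple algebra $\cE\otimes_{\Qbar}\Cp$, so it is defined over $\Qbar$. Hence $P_A$ is defined over $\Qbar$. \qed

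\subsection{Proof of Theorem~\ref{T:A}}
We recall the modular description of $\pi$; see \cite{Dr}, \cite[Part III]{BC} and \cite[Chapters 5 and 6]{RZ}. The point $\pi(\tau)\in S(\Qbar)$ corresponds to an abelian surface $A$ over $\Qbar$ with an action of an order of $B$. This surface has good reduction, and the choice of the preimage $\tau$ identifies the commutant of $B$ in $\End(A_0)\otimes\Q$ with $B'$.

The four-dimensional space $H$ is thus a tensor product $H_1\otimes H_2$ of two planes, with $B$ acting on the first and $B'$ on the second. Since $F^1$ is stable under $B$, we have $F^1=H_1\otimes l$ for a line $l\subset H_2$. The period morphism of Drinfeld's moduli space is the inclusion $\Omega\subset\mathbf P^1$ \cite[Chapter 5]{RZ}. This means that $l$ corresponds to $\tau$ under the $B'^\times$-equivariant isomorphism $\mathbf P(H_2)\simeq\mathbf P^1$.

Take for $I$ the multiplicative group of $B'$. Then \eqref{bas} holds, and $P_A$ is the stabilizer of $\tau$ in $I_{\Cp}=\mathrm{GL}_2$. By our choice of the isomorphism $B'\otimes\Q_p\simeq M_2(\Q_p)$, we have $B'\otimes\Qbar=M_2(\Qbar)$ inside $M_2(\Cp)$. So $P_A$ is defined over $\Qbar$ if and only if $\tau$ is algebraic. Theorem~\ref{T:A} now follows from Theorem~\ref{T:C}. \qed

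\end{document}
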